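\documentclass[11pt, a4paper, reqno]{amsart}
\usepackage[left=30mm, right=30mm, top=25mm, bottom=25mm]{geometry}
\usepackage{amsmath, amssymb, amsthm, enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ddiv}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Ycal}{\mathcal{Y}}

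\title{Tropical linear spaces that are not limits of tropicalizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A tropical linear space or tropical lattice that is not realizable might still be a limit of tropicalizations of varieties of growing degree. We prove that this is impossible, in every characteristic, as soon as a V\'amos minor is present. We also show that the Bergman class of a matroid with a V\'amos minor is never a limit of multiples of classes of irreducible varieties. This answers a question of Huh in the negative over every field. Finally, we construct matroids whose basis generating polynomials are not volume polynomials over any field. The main tool is a volume function, built from covolumes, that survives passage to the limit.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a field of any characteristic with a valuation $\val\colon K\to\R\cup\{\infty\}$ and valuation ring $\Ocal_K$. A closed subscheme $X$ of pure dimension in the torus $\Gm^n$ over $K$ has a tropicalization $\trop(X)\subset\R^n$, which is a weighted polyhedral complex of the same dimension \cite{MS}. Varieties are irreducible and matroids are loopless. For $\varnothing\ne S\subset[n]$ we write
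\[
m_S(w):=-\min_{i\in S}w_i .
\]
The \emph{Bergman fan} of a matroid $M$ on $[n]$ is
\[
\Sigma_M:=\{w\in\R^n \colon m_j(w)\le m_S(w)\text{ whenever } j\in\cl(S)\}.
\]

\subsection{Tropical lattices and tropical linear spaces}

El Maazouz \cite{El} described the tropicalization of an $\Ocal_K$-lattice in $K^n$ through its \emph{entropy vector} $h=(h_J)_{J\subset[n]}$, which records least valuations of minors. Its finite part is
\[
\Sigma_h:=\{v\in\R^n\colon\text{the sets $J$ that maximize $\textstyle\sum_{j\in J}v_j-h_J$ cover $[n]$}\}.
\]
The same formula attaches a \emph{tropical lattice} $\Sigma_h$ to the entropy vector of any loopless valuated bimatroid \cite[Section 4]{El}.

Let $r$ be the largest size of a set $J$ with $h_J<\infty$. On sets of size $r$, the function $h$ is a valuated matroid. Maximizing only over these sets defines its \emph{tropical linear space} $\Lambda_h$, see \cite{Speyer}. The $r$-sets with $h_J<\infty$ are the bases of the \emph{underlying matroid}, and those that maximize at $v\in\Lambda_h$ are the bases of the \emph{initial matroid} $M_v$. Near $v$, the space $\Lambda_h$ agrees with $v+\Sigma_{M_v}$. Its recession fan is the Bergman fan of the underlying matroid.

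\subsection{Limits of algebraic varieties}

Non-realizable tropical lattices and linear spaces behave very much like realizable ones, and Bergman fans even satisfy the Hodge--Riemann relations \cite{AHK}. One explanation would be that all of them are limits of algebraic objects. We consider three versions of this idea.

\begin{definition}
A polyhedral set $\Lambda\subset\R^n$ of dimension $r$ is \emph{approximable} if there are valued fields $K_k$ and closed subschemes $X_k\subset\Gm^n$ of pure dimension $r$ over $K_k$ with $\trop(X_k)\to\Lambda$. This means that each point of $\Lambda$ is a limit of points of $\trop(X_k)$, and that each compact set disjoint from $\Lambda$ is disjoint from $\trop(X_k)$ for large $k$.
\end{definition}

\begin{definition}
Let $\Delta_M$ be the homology class defined by $\Sigma_M$ in the permutohedral variety over an algebraically closed field $\Bbbk$. The matroid $M$ is \emph{numerically realizable} over $\Bbbk$ if $\Delta_M=\lim c_k[X_k]$ for some subvarieties $X_k$ and some numbers $c_k>0$.
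\end{definition}

\begin{definition}[\cite{GHMSW}]
A \emph{volume polynomial} of degree $e$ over $\Bbbk$ is a limit of nonnegative multiples of polynomials $(x_1D_1+\dots+x_sD_s)^e$, where the $D_i$ are semiample divisors on a projective variety of dimension $e$ over $\Bbbk$.
\end{definition}

Huh asked whether every matroid is numerically realizable \cite[Section 4.3]{Huh14}. The question is restated in \cite{Yu}.

\begin{remark}
Ingleton and Main \cite{IM} proved that the V\'amos matroid is not algebraic. By a theorem of Yu \cite{Yu}, its Bergman fan is therefore not \emph{equal} to a tropicalization. That argument uses exact algebraic dependence, which a small perturbation destroys, so it says nothing about limits. Obstructions to approximating tropical fans were found by Babaee and Huh \cite{BH} and by Adiprasito and Babaee \cite{AB}, but their examples are not Bergman fans. Draisma and Rinc\'on \cite{DR} used the V\'amos matroid to find a Bergman fan that, with weights one, is not the variety of a tropical ideal.
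\end{remark}

\subsection{Main results}

The \emph{V\'amos matroid} $V_8$ has rank four on $[8]$. Its bases are all sets of size four except
\[
1234,\quad 1256,\quad 3456,\quad 1278,\quad 3478 .
\]

\begin{theorem}\label{thm:A}
Let $\Lambda$ be a tropical linear space whose underlying matroid, or one of whose initial matroids, has $V_8$ as a minor. Then $\Lambda$ is not approximable, and neither is any tropical lattice $\Sigma_h$ with $\Lambda_h=\Lambda$.
\end{theorem}

\begin{theorem}\label{thm:B}
A matroid that has $V_8$ as a minor is not numerically realizable over any field.
\end{theorem}

\begin{theorem}\label{thm:C}
There is a matroid whose basis generating polynomial is not a volume polynomial over any field.
\end{theorem}

\begin{remark}
Every matroid on at most seven elements is linear over some field \cite{Oxley}. So $V_8$ is a smallest matroid for which the conclusion of Theorem~\ref{thm:B} holds. A Lorentzian polynomial that is not a volume polynomial over any field appears in \cite[Example 14]{Huh22}, but it is not the generating polynomial of a matroid. Our method needs rank at least four, so it does not address the question on the Fano matroid in \cite{Huh26}.
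\end{remark}

\begin{example}
Put $h_J=0$ if $J$ is independent in $V_8$, and $h_J=\infty$ otherwise. This is the entropy vector of the bimatroid $(I,J)\mapsto h_J$ with four rows. The tropical lattice $\Sigma_h\subset\R^8$ is not a limit of tropicalizations of fourfolds, whatever their degrees and ground fields.
\end{example}

\begin{example}
Give the basis $5678$ of $V_8$ the value $1$, and all other bases the value $0$. The induced subdivision of the matroid polytope has two maximal cells. One is a graphic matroid, and the other is realized by pairs of general points on four general concurrent lines in $\mathbb P^3$. So near each of its points, this tropical linear space is the tropicalization of a linear space. By Theorem~\ref{thm:A}, it is nevertheless not approximable.
\end{example}

\section{An asymptotic covolume}\label{sec:2}

In this section we attach a volume function to a limit of tropicalizations. It is built from lengths of torsion $\Ocal_K$-modules, that is, from differences of covolumes in the sense of \cite[Section 2]{El}. Asymptotic lengths of this kind are the non-Archimedean volumes of \cite{BGJKM,BE}. We need a version that sees only a neighborhood of one point of the tropicalization.

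A \emph{function} will mean a continuous rational piecewise affine function on $\R^n$. It is \emph{conical} if it is positively homogeneous. Every function is a difference of two convex ones, which can be chosen conical if the function is conical. We fix a convex conical function $\nu$ that is positive away from $0$.

Let $Y$ be an effective tropical cycle of dimension $e$. We regard the intersection product $g_1\cdots g_e\cdot Y$ of \cite{AR} as a finitely supported measure. It is local, symmetric and multilinear in the $g_i$, and it is nonnegative when they are convex. If $f$ has compact support, then summation by parts on the tropical curve $g_2\cdots g_e\cdot Y$ gives
\begin{equation}\label{eq:parts}
\int f\,d(g\,g_2\cdots g_e\cdot Y)=\int g\,d(f\,g_2\cdots g_e\cdot Y).
\end{equation}
Taking $g=1$ shows that $f\,g_2\cdots g_e\cdot Y$ has total mass zero. So if $g$ and $g'$ agree on $Y\cap\Omega$ outside a compact subset of an open set $\Omega$, then $g^e\cdot Y$ and $g'^{\,e}\cdot Y$ give $\Omega$ the same mass.

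\begin{definition}
Let $X_k\subset\Gm^n$ have pure dimension $e$ over discretely valued fields $K_k$ with values in $\Q$, and let $c_k>0$. Suppose that, for all convex $g_1,\dots,g_e$, the measures $c_k\,g_1\cdots g_e\cdot\trop(X_k)$ converge weakly on an open set $\Omega$. We denote the limits by $g_1\cdots g_e\cdot T$, and call $T$ a \emph{limit cycle} of dimension $e$ on $\Omega$.
\end{definition}

There are countably many functions. So a limit cycle exists along a subsequence whenever each of these sequences of measures is bounded on compact subsets of $\Omega$. For $S=g_1\cdots g_j\cdot T$, let $\supp S$ be the closure of the union of the supports of all the measures $g_{j+1}\cdots g_e\cdot S$.

\begin{lemma}\label{lem:local}
Let $T$ be a limit cycle of dimension $e$ on a neighborhood of $\{\nu\le1\}$, supported on a rational fan of dimension $e$. Let $S=g_1\cdots g_j\cdot T$ with $j<e$.
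\begin{enumerate}
\item If $g$ agrees with an affine function on $U\cap\supp S$, where $U$ is open, then $g\cdot S$ vanishes on $U$.
\item If $g_1,\dots,g_e$ are conical, then $g_1\cdots g_e\cdot T$ is concentrated at $0$.
\item If $\nu^e\cdot T=0$, then $0\notin\supp T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identity \eqref{eq:parts} passes to the limit. For (1), subtract the affine function from $g$ and apply \eqref{eq:parts} to all $f$ supported in $U$. For (2), refine the fan so that every $g_i$ is linear on its cones. By (1), each factor $g_i$ moves the support into the next lower skeleton.

For (3), let $g$ be convex and let $\kappa$ be large. The convex function $\max(g,\kappa(\nu-\frac12))$ equals $g$ where $\nu\le\frac14$, and equals $\kappa(\nu-\frac12)$ where $\frac34\le\nu\le1$. So the mass of $g^e\cdot T$ on $\{\nu<\frac14\}$ is at most the mass of $\kappa^e\nu^e\cdot T$, which is zero. Finally, $g_1\cdots g_e\cdot T\le(g_1+\dots+g_e)^e\cdot T$ for convex $g_i$.
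\end{proof}

For conical functions, we identify the measure in (2) with its mass. A \emph{cutting function} is a maximum of finitely many integral linear forms. A \emph{section} of $T$ is a product $S=N_1\cdots N_j\cdot T$ with an ordered list of cutting functions, and its dimension is $e-j$.

\begin{proposition}\label{prop:vol}
Let $T$ be as in Lemma~\ref{lem:local}. There are real numbers $\vol_S(L)\ge0$, defined for all sections $S$ of $T$ and all conical functions $L$, with the following properties. Here $s=\dim S$.
\begin{enumerate}[label=\textup{(V\arabic*)}]
\item\label{V1} If $L$ is convex, then $\vol_S(L)=L^s\cdot S$.
\item\label{V2} If $L\le L'$ on $\R^n$, then $\vol_S(L)\le\vol_S(L')$.
\item\label{V3} $\vol_S(L)+\vol_S(L')\le\vol_S(\min(L,L'))+\vol_S(\max(L,L'))$.
\item\label{V4} If $s\geq1$, $N$ is a cutting function and $u\in\Q_{\ge0}$, then
\[
\vol_S(L)\le\vol_S(L-uN)+s\,u\,\vol_{N\cdot S}(L).
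\]
\end{enumerate}
\end{proposition}

\begin{proof}
We may enlarge each $K_k$ so that its residue field is infinite. Enumerate all functions, and let $\Tcal_k$ be a projective toric scheme over $\Ocal_{K_k}$ on whose cells the first $k$ functions are affine. We use the dictionary of \cite[Chapter 3]{BPS}, with signs chosen as follows. Each of these functions is a $\Q$-Cartier divisor on $\Tcal_k$. It is effective if the function is nonnegative, semiample if the function is convex, and vertical if the function has compact support. Cutting functions are globally generated.

The closure of $X_k$ in $\Tcal_k$ is flat over $\Ocal_{K_k}$. For $S=N_1\cdots N_j\cdot T$ and large $k$, we cut it successively by general global sections of $N_1,\dots,N_j$, and obtain a scheme $\Ycal=\Ycal_{S,k}$. We make these choices inductively, so that $\Ycal_{N\cdot S,k}\subset\Ycal_{S,k}$. A general global section is a nonzerodivisor on the special fiber, so $\Ycal$ is flat. Hence effective vertical toric Cartier divisors restrict to effective Cartier divisors on $\Ycal$.

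We multiply all lengths and degrees by the valuation of a uniformizer, and we write $h^i$ for the length of $H^i$. If $f\ge0$ has compact support, then
\begin{equation}\label{eq:degree}
\deg\big(g_1\cdots g_s\cdot[f\cap\Ycal]\big)=\int f\,d\big(g_1\cdots g_s\,N_1\cdots N_j\cdot\trop(X_k)\big).
\end{equation}
This is the usual comparison of algebraic and tropical intersection numbers. Indeed, we may take the $g_i$ convex and cut by their general global sections, which is stable intersection on the tropical side \cite{OP}. This reduces \eqref{eq:degree} to the case of a finite scheme, where it is the definition of the divisor $f$.

Let $W=\delta\max(1-\nu,0)$. We define
\[
\vol_S(L):=\lim_{\delta\to0}\ \lim_{k\to\infty}\ \lim_{m\to\infty}\ \frac{c_k\,s!}{\delta\,m^{s+1}}\ h^0\big(mW\cap\Ycal,\ \Ocal(mL)\big).
\]
Here $1/\delta$ runs through the positive integers and $m$ through the factorials, and each limit is taken in $[0,\infty]$ along a fixed nonprincipal ultrafilter. Finiteness will follow from \ref{V1} and \ref{V2}. The restriction of a divisor to $mW$ depends only on the values of its function on $\{\nu\le1\}$. There, $-W$ equals the convex function $\delta\nu-\delta$.

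We use a standard form of asymptotic Riemann--Roch. Fix finitely many globally generated line bundles on a projective scheme of dimension at most $s$ over an Artinian ring. If $P$ is a sum of $O(m)$ of them, then
\begin{equation}\label{eq:RR}
h^0(P)=P^s/s!+O(m^{s-1}),\qquad h^i(P)=O(m^{s-1})\quad\text{for } i>0 .
\end{equation}
This follows from Fujita vanishing, because a fixed twist changes each $h^i$ by $O(m^{s-1})$; see \cite[Section 1.4]{Laz} and \cite[Section 3]{BGJKM}. Below, $m_0$ is an integer, fixed once $k$ and $\delta$ are, that clears all denominators.

\smallskip
\noindent\emph{Proof of \ref{V1}.} The sheaf $\Ocal(mL)|_{mW\cap\Ycal}$ has a filtration whose quotients are the line bundles $mL-jW$ on $m_0W\cap\Ycal$, for $j=0,m_0,\dots,m-m_0$. We apply \eqref{eq:RR} to these quotients and use \eqref{eq:degree}. The two inner limits equal
\[
\int_0^1 d\sigma\int\max(1-\nu,0)\ d\big((L+\sigma\delta\nu)^s\cdot S\big).
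\]
By Lemma~\ref{lem:local}(2), this tends to $L^s\cdot S$ as $\delta\to0$.

\smallskip
\noindent\emph{Proof of \ref{V2}.} Put $V=\min(L'-L,W)$. On each cell, either $V=W$ or $V=L'-L$. Checking the two cases, we see that the natural map $\Ocal(mL)\to\Ocal(mL')$ on $mW\cap\Ycal$ has kernel
\[
\mathcal K=\Ocal\big(m(L-W+V)\big)\big|_{mV\cap\Ycal}.
\]
It is filtered by the line bundles $m(L-W)+jV$ on $m_0V\cap\Ycal$, for $j=m_0,2m_0,\dots,m$.

Write $L=P-Q$ and $L'-L=P'-Q'$ with $P,Q,P',Q'$ convex and conical. Put
\[
R=P+P'+\delta\nu,\qquad C=\max(Q',\ P'+\delta\nu-\delta).
\]
On $\{\nu\le1\}$ we have $V=P'-C$. So, up to a constant,
\[
m(L-W)+jV=mR-\big(mQ+(m-j)P'+jC\big).
\]
The divisor in parentheses is globally generated, so it has a global section that is a nonzerodivisor on $m_0V\cap\Ycal$. Hence each quotient of the filtration embeds in $\Ocal(mR)$. By \eqref{eq:RR} and \eqref{eq:degree}, the two inner limits for $h^0(\mathcal K)$ are at most $\delta^{-1}\int V\,d(R^s\cdot S)$. This is zero, because $R$ is conical and $V(0)=0$.

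\smallskip
\noindent\emph{Proof of \ref{V3}.} The divisors $\max(L,L')-L$ and $\max(L,L')-L'$ are effective and disjoint. So we have an exact sequence of vector bundles
\[
0\to\Ocal(m\min(L,L'))\to\Ocal(mL)\oplus\Ocal(mL')\to\Ocal(m\max(L,L'))\to0 .
\]
It stays exact on $mW\cap\Ycal$, and $H^0$ is left exact.

\smallskip
\noindent\emph{Proof of \ref{V4}.} Put $\Ycal'=\Ycal_{N\cdot S,k}$. As $\Ycal'$ is flat, $mW\cap\Ycal'$ is an effective Cartier divisor of class $N$ on $mW\cap\Ycal$. Therefore
\[
h^0(mW\cap\Ycal,mL)\le h^0(mW\cap\Ycal,mL-muN)+\sum_{0\le j<mu}h^0(mW\cap\Ycal',mL-jN).
\]
Since $N$ is globally generated, each summand is at most $h^0(mW\cap\Ycal',mL)$. Passing to the limit gives \ref{V4}.
\end{proof}

\section{Proof of the main results}\label{sec:3}

\subsection{The V\'amos obstruction}

From now on we identify $\R^n/\R\mathbf 1$ with $\{w_1=0\}$, we view Bergman fans in this space, and we take $\nu(w)=\max_iw_i-\min_iw_i$.

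\begin{proposition}\label{prop:vamos}
Let $M$ be a matroid of rank $e+1$ on $[n]$ whose restriction to $[8]$ is $V_8$. Let $T$ be a limit cycle of dimension $e$ on a neighborhood of $0$, with $\supp T\subset\Sigma_M$. Then $0\notin\supp T$.
\end{proposition}

In a projective space, three pairwise coplanar lines that do not lie in one plane have a common point. Ingleton and Main \cite{IM} proved the analogous statement for field extensions. Step~2 below is an asymptotic version of it.

\begin{proof}
Suppose that $0\in\supp T$. After rescaling the valuations, we may assume that $T$ is defined near $\{\nu\le1\}$.

\smallskip
\noindent\textbf{Step 1: intersection numbers.} Consider the multilinear form $g_1\cdots g_e\cdot T$ on functions that are linear on the cones of the permutohedral fan. By Lemma~\ref{lem:local}(1), it depends only on their restrictions to $\Sigma_M$, and it vanishes when one of them is linear. For a nonempty proper flat $F$, let $x_F$ be the function with value $1$ at the indicator vector of $F$ and value $0$ on the other rays. If $F$ and $G$ are incomparable, then $x_G\cdot T$ is supported on the cones containing the ray of $G$, and $x_F$ vanishes on these cones. So $x_Fx_G\cdot T=0$.

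The form therefore factors through the top degree of the Chow ring of $M$, which has dimension one \cite{AHK}. Hence it equals $\lambda\deg_M$ for some $\lambda\ge0$. By Lemma~\ref{lem:local}(3) we have $\lambda\neq0$, and we normalize $\lambda=1$. We recall the formula of Backman, Eur and Simpson \cite{BES}:
\begin{equation}\label{eq:DHR}
\deg_M(m_{S_1}\cdots m_{S_e})=
\begin{cases}
1&\text{if }\rk\big(\bigcup_{j\in J}S_j\big)\ge|J|+1\text{ for all }\varnothing\ne J\subset[e],\\
0&\text{otherwise.}
\end{cases}
\end{equation}

Let $S=m_{[n]}^{\,e-3}\cdot T$, a section of dimension three. Triple products below are taken on $S$. Put
\[
a=m_{12},\quad b=m_{34},\quad c=m_{56},\quad d=m_{78},\quad
\alpha=\max(a,b,c,d),\quad \beta=\max(c,d).
\]
We have $\alpha\ge0$ everywhere. On $\Sigma_M$ we have $\alpha=\beta$, since $5678$ is a basis of $V_8$. By \eqref{eq:DHR}, every product containing $a^2$, $b^2$, $c^2$ or $d^2$ is zero, and
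\[
abc=abd=ab\alpha=1 .
\]
Next we set
\[
\Pi=\min(a,b,c),\qquad A=a+b+c-\Pi=\max(a+b,\,a+c,\,b+c),
\]
so that $A$ is a cutting function. We claim that
\begin{equation}\label{eq:A}
abA=acA=bcA=1 .
\end{equation}
Since $1234$ is a circuit, we have $w_1=w_2$ on $\Sigma_M\cap\{a>b\}$. So $a$ is linear there, and $a\cdot S$ vanishes on $\{a>b\}$. In the same way it vanishes on $\{a>c\}$. Thus $A=b+c$ on $\supp(a\cdot S)$, which gives $abA=acA=abc$. Similarly $A=a+c$ on $\supp(b\cdot S)$, which gives $bcA=abc$.

\smallskip
\noindent\textbf{Step 2: a lower bound.} We claim that for all rational $t,\varepsilon>0$,
\begin{equation}\label{eq:lower}
\vol_S(\Pi+ta+tb+\varepsilon c)\ge6t^2\varepsilon .
\end{equation}
We first bound volumes on $A\cdot S$ from above. Let $s,x,y,z\ge0$ be rational. Applying \ref{V4} with $N=a$, and then with $N=b$, gives
\begin{align*}
\vol_{A\cdot S}(s\Pi+xa+yb+zc)\le{}&2x\vol_{aA\cdot S}(s\Pi+xa+yb+zc)\\
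&+2y\vol_{bA\cdot S}(s\Pi+yb+zc)+\vol_{A\cdot S}(s\Pi+zc).
\end{align*}
By \ref{V2}, we may replace $\Pi$ by $a$, $b$ and $c$ in the three terms on the right, in this order. The functions become convex, so \ref{V1} and \eqref{eq:A} give
\begin{equation}\label{eq:surface}
\vol_{A\cdot S}(s\Pi+xa+yb+zc)\le2(xy+xz+yz).
\end{equation}
For rational $s\in[0,1]$, take $x=y=1+t-s$ and $z=1+\varepsilon-s$, and let $L_s=s\Pi+xa+yb+zc$. Then $L_s=L_0-sA$, and $L_0$ is convex. We apply \ref{V4} with $N=A$ along finer and finer subdivisions of $[0,1]$. By \eqref{eq:surface}, we obtain
\[
\vol_S(L_1)\ge L_0^3-\int_0^1 6(xy+xz+yz)\,ds .
\]
The integrand is $-\frac{d}{ds}(6xyz)$, and $L_0^3$ is the value of $6xyz$ at $s=0$. So the right side equals $6t^2\varepsilon$, which proves \eqref{eq:lower}. The same bound holds with $d$ in place of $c$.

Now fix $t=\frac14$ and $\varepsilon\le\frac12$, and put $H=ta+tb+\varepsilon\alpha$. From these two bounds, \ref{V2} and \ref{V3}, we get
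\begin{equation}\label{eq:super}
12t^2\varepsilon\le\vol_S\big(\min(a,b)+H\big)+\vol_S\big(\min(a,b,c,d)+H\big).
\end{equation}

\smallskip
\noindent\textbf{Step 3: the first term.} We apply \ref{V4} with $N=a$ and $u=t$, followed by \ref{V2} and \ref{V1}:
\begin{align*}
\vol_S(\min(a,b)+H)&\le\vol_S\big(\min(a,b)+tb+\varepsilon\alpha\big)+3t\vol_{a\cdot S}\big(\min(a,b)+H\big)\\
&\le\big((1+t)b+\varepsilon\alpha\big)^3+3t\,a\big((1+t)a+tb+\varepsilon\alpha\big)^2\\
&=6t^2\varepsilon+O(\varepsilon^2).
\end{align*}

\smallskip
\noindent\textbf{Step 4: the second term.} Let $G_0=\min(a,b,c,d)+H$. Since $H\le\alpha$, we have $G_0\le\alpha+\min(c,d)$. Put $G_1=\min(G_0,\beta+c)$ and $G_2=\min(G_1,\beta+d)$. Since $\max(G_0,\beta+c)\le\alpha+c$, properties \ref{V1}--\ref{V3} give
\[
\vol_S(G_0)+(\beta+c)^3\le\vol_S(G_1)+(\alpha+c)^3 .
\]
The two cubes are equal, because $\alpha=\beta$ on $\Sigma_M$. So $\vol_S(G_0)\le\vol_S(G_1)$, and in the same way $\vol_S(G_1)\le\vol_S(G_2)$. But $G_2\le\beta+\min(c,d)=c+d$. Hence
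\[
\vol_S(G_0)\le(c+d)^3=0 .
\]
Inequality \eqref{eq:super} now reads $12t^2\varepsilon\le6t^2\varepsilon+O(\varepsilon^2)$, which is false for small $\varepsilon$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

\begin{proof}
The class of limits of $r$-dimensional tropicalizations is closed under translations, dilations and limits. The space $\Lambda_h$ is the limit of $\Sigma_h-s\mathbf 1$ as $s\to\infty$. The Bergman fans of the underlying and initial matroids of $\Lambda$ are limits of dilated translates of $\Lambda$.

If a matroid $M'$ has a V\'amos minor, then $M'/F$ has a V\'amos restriction for some flat $F$. Near the indicator vector of $F$, the fan $\Sigma_{M'}$ is a translate of the Bergman fan of $M'|F\oplus M'/F$. So it suffices to show that $\Sigma_M$ is not approximable, for $M$ as in Proposition~\ref{prop:vamos}.

Suppose that it is. After extending the fields, choose points $x^{(k)}\in X_k$ whose valuations tend to $0$. Replace $X_k$ by a subvariety of dimension $e$ through $x^{(k)}$ on which the first coordinate is constant, and divide all coordinates by this constant. We are now in $\{w_1=0\}$, and the sets $Y_k=\trop(X_k)$ satisfy the following condition:
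\begin{itemize}
\item[$(\ast)$] each compact set disjoint from $\Sigma_M$ misses $Y_k$ for large $k$, and each neighborhood of $0$ meets $Y_k$ for large $k$.
\end{itemize}

We first reduce to discretely valued fields. A slight rescaling makes the valuation rational on the prime field of $K_k$. Choose a tropical basis of $X_k$. Let $z$ be the list of its nonzero coefficients and of the coordinates of $x^{(k)}$, and let $Z$ be the Zariski closure of $z$ in a torus over the prime field. For $z'$ in a dense open subset of $Z$, the specialized equations define a scheme of pure dimension $e$ through the specialized point. By the fundamental theorem of tropical geometry \cite[Theorem 3.2.3]{MS}, we can choose such a $z'$ over a discretely valued field with values in $\Q$, with $\val(z')$ arbitrarily close to $\val(z)$. The new tropicalization lies in the tropical hypersurfaces of the specialized equations. So $(\ast)$ is preserved if the approximations are good enough.

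It remains to find the constants $c_k$. Choose an integral linear map $\pi$ to $\R^e$ whose kernel meets $\Sigma_M$ only at $0$, and let $\rho=\|\pi(\cdot)\|_\infty$. The measure $\rho^e\cdot Y_k$ is supported on $\ker\pi$. Let $d_k$ be its mass on $\{\nu<1\}$.

Take rational $t>0$ and $R>1$ with $\Sigma_M\cap\{\rho\le3t\}\subset\{\nu<R\}$. For large $k$, the set $Y_k$ misses both $\{\rho\le3t,\ \nu=R\}$ and $\{\rho=0,\ 1\le\nu\le R\}$. Let $g$ be convex, and let $\kappa$ be large in terms of $g,t,R$. On $\{\nu\le R\}$, the function $\max(g,\kappa(\rho-2t))$ equals $g$ where $\rho\le t$, and equals $\kappa(\rho-2t)$ where $\rho\ge3t$. Comparing masses as after \eqref{eq:parts}, we get
\[
(g^e\cdot Y_k)\big(\{\rho<t,\ \nu<R\}\big)\le\kappa^e d_k .
\]
If $g=\nu(\cdot-q)$ for a rational point $q\in Y_k$ near $0$, then the left side is positive. So $d_k>0$. With $c_k=1/d_k$, the same inequality bounds all our measures on compact sets, so a subsequence defines a limit cycle $T$. By $(\ast)$, it is supported on $\Sigma_M$, and $\rho^e\cdot T$ has mass one at $0$. This contradicts Proposition~\ref{prop:vamos}.
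\end{proof}

\subsection{Proof of Theorems \ref{thm:B} and \ref{thm:C}}

Let $M$ be a matroid of rank $r$ on $E$, and put $e=r+2$. Let $J_M$ be the set of nonnegative integer vectors $\gamma$, indexed by the flats of $M$, such that
\[
\sum_F\gamma_F=e\qquad\text{and}\qquad\sum_{F\subset G}\gamma_F\le\rk(G)+2\quad\text{for every flat }G .
\]
These are the bases of the polymatroid in which a nonempty family of flats has rank $2$ more than its union. Put $P_M=\sum_{\gamma\in J_M}x^\gamma/\gamma!$. Both theorems follow from the next one, which we prove in Section~\ref{sec:4}.

\begin{theorem}\label{thm:D}
If $M$ has $V_8$ as a minor, then $P_M$ is not a limit of volume polynomials, even if the field varies along the sequence.
\end{theorem}

We write $M\oplus U$ for the matroid obtained by adding a set $U$ of three coloops to $M$.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Suppose that $c_k[X_k]\to\Delta_M$. For $\varnothing\ne S\subsetneq E$, choose non-parallel elements $i\in S$ and $j\notin S$. The class $m_{ij}$ is trivial on the boundary divisor indexed by $S$, while $\deg_M(m_{ij}m_E^{r-2})=1$. So $X_k$ meets the torus for large $k$.

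The forgetful map from the permutohedral variety of $E\cup U$ to that of $E$ is flat, with irreducible fibers over the torus \cite{LM}. It pulls $\Delta_M$ back to $\Delta_{M\oplus U}$. So the preimage of $X_k$ is a variety of dimension $e$, and $c_k$ times its class tends to $\Delta_{M\oplus U}$. Restrict to it the globally generated divisors $m_{F\cup U}$, where $F$ runs through the flats of $M$. By \eqref{eq:DHR}, multiples of their volume polynomials tend to $P_M$. This contradicts Theorem~\ref{thm:D}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
For $N\ge6$, take $N$ elements for each flat $F$ of $V_8$. The subsets whose vector of counts lies in $J_{V_8}$ are the bases of a matroid $M_N$ of rank six. In its basis generating polynomial, set every variable belonging to $F$ equal to $x_F/N$. Such a substitution preserves volume polynomials, and the result is
\[
\sum_{\gamma\in J_{V_8}}N^{-6}\prod_F\binom{N}{\gamma_F}\,x^\gamma .
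\]
This tends to $P_{V_8}$ as $N\to\infty$. By Theorem~\ref{thm:D}, the matroid $M_N$ has the required property for all large $N$.
\end{proof}

\section{Beyond subvarieties of tori}\label{sec:4}

A volume polynomial provides nef divisors, but no map to a torus. To prove Theorem~\ref{thm:D}, we construct such a map from the intersection numbers. We start with a stable algebraic version of an equality case of Minkowski's quadratic inequality, which is due to Bol \cite{Bol} for convex bodies. The proof refines the usual proof of Siu's bigness criterion \cite[Theorem 2.2.15]{Laz}.

\begin{lemma}\label{lem:bol}
Let $H_k,A_k$ be nef $\Q$-divisors on projective varieties of dimension $e\ge2$. Suppose that $H_k^e$, $H_k^{e-1}A_k$ and $H_k^{e-2}A_k^2$ have the same positive limit. Then $H_k-(1-\varepsilon_k)A_k$ is pseudoeffective for some $\varepsilon_k\to0$.
\end{lemma}

\begin{proof}
Let $H$ be very ample of degree $\delta$ on a variety of dimension $l\ge1$, and let $L$ be a line bundle with $LH^{l-1}=x\delta\ge0$. Then $h^0(L)\le\delta(x+l)^l/l!$. This is clear for curves. In general it follows by induction, on restricting $L-iH$ for $0\le i\le x$ to a general member of $|H|$.

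Now let $H$ and $A$ be very ample on a variety of dimension $e$. Put $a_j=H^{e-j}A^j$, and let $s$ be rational with $0<s<a_1/a_2$. We restrict $mH-jA$, for $0\le j<ms$, to a general member of $|A|$, and use the bound above. This gives
\[
h^0(mH-msA)\ge\frac{m^e}{e!}\Big(a_0-e\,a_1^{2-e}\int_0^s(a_1-ua_2)^{e-1}\,du\Big)-O(m^{e-1}).
\]
By scaling and perturbation, $H-sA$ is pseudoeffective for any nef $\Q$-divisors $H,A$ such that $s<a_1/a_2$ and the bracket is positive. Fix $s<1$. If $a_0,a_1,a_2$ all tend to $a>0$, then the bracket tends to $a(1-s)^e>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Suppose that $P_M$ is such a limit. After normalizing, perturbing and rescaling, we obtain normal projective varieties $X_k$ of dimension $e$ with ample $\Q$-divisors $H_F$, one for each flat, such that
\begin{equation}\label{eq:numbers}
\prod_FH_F^{\gamma_F}\longrightarrow
\begin{cases}1&\text{if }\gamma\in J_M,\\0&\text{otherwise.}\end{cases}
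\end{equation}
We omit the index $k$ from divisors, and $\varepsilon$ stands for a positive rational sequence that tends to $0$. We take $H:=H_E$ effective.

We work with $\Q$-Cartier divisors on normal birational models of $X_k$, identified with their pullbacks. Two such divisors $D,D'$ have a maximum on a suitable model, and its differences with $D$ and $D'$ are effective and disjoint. No curve lies in both differences, so a maximum of nef divisors is nef.

An effective divisor $B$ is \emph{negligible} if $\varepsilon H-B$ is pseudoeffective for some $\varepsilon$. We write $D\lesssim D'$ if $D\le D'+B$ with $B$ negligible, and $D\approx D'$ if $D\lesssim D'\lesssim D$. These relations are transitive and compatible with maxima. Intersection numbers of nef divisors $\lesssim 2H$ are monotone for $\lesssim$, up to $o(1)$. This gives the following criterion.
\begin{itemize}
\item[$(\dagger)$] Let $D\lesssim D'\lesssim H$ be nef. If $D^lH^{e-l}$ and $D'^{\,l}H^{e-l}$ have the same limit for every $l$, then $D\approx D'$.
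\end{itemize}
Indeed, Lemma~\ref{lem:bol} applies to $D+H$ and $D'+H$, and shows that $D-D'+\varepsilon H$ is pseudoeffective. If $D\le D'+B$ with $B$ negligible, then $D'+B-D$ is therefore negligible too.

\smallskip
\noindent\textbf{Step 1: ordering the divisors.} Let $F\subset G$ be flats. By \eqref{eq:numbers}, replacing at most two factors $H_G$ by $H_F$ in a product $H_G^lH^{e-l}$ does not change its limit. So Lemma~\ref{lem:bol} applies to $H_G+H$ and $H_F+H$. The case $G=E$ shows that $2H-H_F$ is pseudoeffective. It then follows, for every $G\supset F$, that $H_G-H_F+\varepsilon H$ is big for some $\varepsilon$.

We may therefore choose each $H_F$, within its $\Q$-linear equivalence class, so that $H_F\le(1+\varepsilon)H$. We claim that then
\[
H_F\lesssim H_G\qquad\text{whenever }F\subset G .
\]
Indeed, there is $H_F'\sim_{\Q}H_F$ with $H_F'\le H_G+\varepsilon H$. The effective divisor $Q=\max(H_F-H_F',0)$ is nef, being a maximum of two $\Q$-principal divisors. Also $Q\le(1+2\varepsilon)H-H_F'$, so $QH^{e-1}\to0$. By Siu's criterion, $\eta H-Q$ is big whenever $\eta H^e>e\,QH^{e-1}$. So $Q$ is negligible, and $H_F\le H_F'+Q\lesssim H_G$.

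\smallskip
\noindent\textbf{Step 2: coordinates.} Put $F_j=\cl(j)$ for $j\in E$, and $F_j=\varnothing$ for $j\in U$. For a large and divisible $m$, choose general members $Z_j=mH_{F_j}+\ddiv(z_j)$ of $|mH_{F_j}|$. For nonempty $S\subset E\cup U$, define the nef divisor
\[
D_S:=\max_{j\in S}\big(-\ddiv(z_j)/m\big).
\]
We claim that
\begin{equation}\label{eq:DS}
D_{S\cup U}\approx H_{\cl(S)}\qquad\text{for all }S\subset E .
\end{equation}
The relation $\lesssim$ follows from Step~1. By \eqref{eq:numbers}, the number $H_F^lH^{e-l}$ tends to $1$ if $l\le\rk(F)+2$, and to $0$ otherwise. So to apply $(\dagger)$ with $D'=H_F$, we only need lower bounds for $l\le\rk(F)+2$.

The three divisors $Z_j$ with $j\in U$ meet in codimension three. So $D_U^lH^{e-l}=H_\varnothing^lH^{e-l}$ for $l\le2$, and \eqref{eq:DS} holds for $S=\varnothing$.

Next let $i\in E$ and $D=\max(H_\varnothing,D_i)$, so that $D\approx D_{\{i\}\cup U}$. For $l\le2$ we have $D^lH^{e-l}\ge H_\varnothing^lH^{e-l}\to1$. The prime divisor $Z_i$ occurs in neither $H_\varnothing$ nor $H_{F_i}$, so the pushforward of $D$ to $X_k$ is at least $H_{F_i}$. Hence
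\[
D^3H^{e-3}\ge DH_\varnothing^2H^{e-3}\ge H_{F_i}H_\varnothing^2H^{e-3}\longrightarrow1 ,
\]
and \eqref{eq:DS} holds for $S=\{i\}$.

Finally, let $S$ be arbitrary and let $l\le\rk(S)+2$. Choose an independent set $I\subset S$ of size $\max(l-2,0)$. The two cases already proved give
\[
D_{S\cup U}^lH^{e-l}\ge H_\varnothing^{\,l-|I|}H^{e-l}\prod_{i\in I}H_{F_i}-o(1)\longrightarrow1 .
\]
This proves \eqref{eq:DS}.

\smallskip
\noindent\textbf{Step 3: the limit cycle.} Let $X_k'$ be the closure of the image of $X_k$ in $\Gm^{E\cup U}/\Gm$ under the functions $z_j$. Since $D_{E\cup U}^e\to1$, it has dimension $e$. With $c_k=\deg(X_k/X_k')/m^e$, we have $c_k\deg X_k'\to1$. We extend scalars to a field of Laurent series, and put $Y_k=c_k\trop(X_k')$. By B\'ezout's theorem, the measures $g_1\cdots g_e\cdot Y_k$ have bounded mass for fixed convex $g_i$. So a subsequence defines a limit cycle $T$.

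Let $\phi\ge0$ be conical. Homogenize the $g_i$ to convex conical functions of one more variable. They define nef toric divisors. Let $\Gamma_k$ be $c_k$ times their product with the closure of $X_k'\times\Gm$. The number $\phi\cdot\Gamma_k$ is the weighted sum of the values of $\phi$ on the rays of a tropical curve. The rays with positive last coordinate contribute $\int\phi\,d(g_1\cdots g_e\cdot Y_k)$, and the other rays contribute nonnegative amounts. Therefore
\begin{equation}\label{eq:moment}
\int\phi\,d(g_1\cdots g_e\cdot Y_k)\le\phi\cdot\Gamma_k=O(1).
\end{equation}
Taking $\phi=\nu$ shows that no mass escapes to infinity. Now take
\[
\phi=\sum_{S\subset E}\ \sum_{j\in\cl(S)}\max(m_j-m_{S\cup U},\,0).
\]
By \eqref{eq:DS}, the divisor $\varepsilon\,m_{E\cup U}-\phi$ pulls back to a pseudoeffective divisor on a model of $X_k$. As $\Gamma_k$ is a product of nef classes, we get $\phi\cdot\Gamma_k\le\varepsilon\,m_{E\cup U}\cdot\Gamma_k\to0$. By \eqref{eq:moment}, the cycle $T$ is supported on $\Theta:=\{\phi=0\}$.

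\smallskip
\noindent\textbf{Step 4: the contradiction.} Choose a flat $F$ such that $M/F$ has a V\'amos restriction. Let $p$ be the point with coordinates $2$ on $U$, $1$ on $F$, and $0$ elsewhere. Near $p$, the set $\Theta$ agrees with $\Sigma_{M\oplus U}$, and hence with a translate of the Bergman fan of $M|F\oplus M/F\oplus U$. This matroid has rank $e+1$. Proposition~\ref{prop:vamos}, applied after a translation, gives $p\notin\supp T$.

On the other hand, extend a basis of $F$ to a basis $I$ of $M$. Let $q'\in\Q^{I\cup U}$ have distinct coordinates, close to those of $p$. Suppose that $q\in\Theta$ has coordinates $q'$ on $I\cup U$. Let $j\in E\setminus I$, and let $i$ minimize $q_i$ among the elements of $I$ in the fundamental circuit of $j$. The inequalities defining $\Theta$, applied to $j$ and then to $i$ in this circuit, give $q_j=q_i$. The circuit lies in $F$ if $j\in F$, and it contains an element of $I\setminus F$ otherwise. So $q$ is determined by $q'$, and it is close to $p$.

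Let $g=m_{I\cup U}(\cdot-q')$. The measure $g^e\cdot Y_k$ is supported on the points that lie over $q'$ modulo $\R\mathbf 1$. Its mass is $D_{I\cup U}^e$, which tends to $1$ by \eqref{eq:DS}. By Step~3, the measure $g^e\cdot T$ is then the unit mass at $q$. Letting $q$ tend to $p$, we get $p\in\supp T$. This contradiction proves the theorem.
\end{proof}

\end{document}
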